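# Hamiltonicity parameterized by independence number, and the Fibonacci dimension of median graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Hamiltonian cycle and minimum path cover can be solved in time $2^{\tilde O(\alpha)}+n^{O(1)}$ on $n$-vertex graphs of independence number $\alpha$. The best previous bound was doubly exponential in $\alpha$. The proof rests on a rerouting theorem for Hamiltonian cycles, which also answers a question of Keevash and Sudakov up to a polylogarithmic factor. As an application, we compute the Fibonacci dimension of every median graph exactly in quasi-polynomial time.

## 1. Introduction

The Fibonacci dimension $\operatorname{fdim}(G)$ is the least dimension of a Fibonacci cube containing $G$ isometrically. Cabello, Eppstein and Klavžar [2] proved that it is NP-hard to compute, and gave an approximation scheme for simplex graphs. They did not determine the exact complexity for simplex graphs, or for the larger class of median graphs.

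Their work identifies the underlying problem. For an $N$-vertex simplex graph, one must find a minimum cover by vertex-disjoint paths in a graph of independence number $\alpha\le\log N$. So the question is how the complexity of Hamiltonicity depends on $\alpha$.

The best previous result is due to Fomin, Golovach, Jedličková, Kratochvíl, Sagunov and Simonov [7], with running time $2^{\alpha^{O(\alpha^2)}}n^{O(1)}$. Before their work, no polynomial algorithm was known even for $\alpha\le3$. We obtain a nearly linear exponent.

**Theorem 1.** There is a deterministic algorithm that, given an $n$-vertex graph $G$ and $k\ge1$, runs in time
$$2^{O(k\log^{71}(2k))}+n^{O(1)}$$
and finds a Hamiltonian cycle, correctly reports that none exists, or finds an independent set of size $k+1$. Within the same bound one can find a minimum path cover or an independent set of size $k+1$. Moreover, Hamiltonian cycle on graphs with $\alpha\le k$ has a kernel with $O(k^4)$ vertices.

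Trying $k=1,2,\dots$ solves both problems in time $2^{\tilde O(\alpha)}+n^{O(1)}$ without knowing $\alpha$. Here $\tilde O(x)$ means $O(x\log^{O(1)}(2x))$. Since $\alpha\le n$, an exponent $\alpha^{1-\varepsilon}$ would give time $2^{O(n^{1-\varepsilon})}$ on all graphs.

The algorithm follows from a structural theorem. A *hierarchy* on an $n$-element set is a rooted binary tree of depth at most $\lceil\log n\rceil$ with that set as its leaves. We identify each node with the set of leaves below it.

**Theorem 2.** Let $G$ be Hamiltonian. For every hierarchy on $V(G)$, some Hamiltonian cycle has only $O(\alpha(G)\log^{70}n)$ edges leaving each node.

Keevash and Sudakov [8] asked whether every Hamiltonian graph with $n\ge C\alpha$ has a cycle of length $n-1$, for an absolute constant $C$. They proved this for $n\ge C\alpha^3$. The exponent was lowered to $7/3$ by Lee and Sudakov [11] and to $11/5$ by Dankovics [5]. Draganić, Munhá Correia and Sudakov [6] reached $n>2\alpha^2+2\alpha$ and repeated the question.

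**Theorem 3.** If $G$ is Hamiltonian, then $G-v$ is Hamiltonian for all but $O(\alpha\log^{68}n)$ vertices $v$. Consequently, $G$ has cycles of every length between $C\alpha\log^{68}(2\alpha)$ and $n$, for an absolute constant $C$.

Finally, we return to Fibonacci cubes. The dimension $d$ of a median graph is the largest dimension of a hypercube in it, so $d\le\log N$.

**Theorem 4.** The Fibonacci dimension of an $N$-vertex median graph can be computed in time $2^{\tilde O(d^2)}N^{O(1)}$, which is quasi-polynomial. For simplex graphs, time $2^{\tilde O(d)}+N^{O(1)}\le N^{(\log\log N)^{O(1)}}$ suffices.

Thus the problem is not NP-hard on median graphs unless all of NP has quasi-polynomial algorithms. The hardness proof in [2] uses 2-simplex graphs. Despite a remark in the arXiv version of [2], these are median only when the underlying graph is triangle-free.

We have not optimized the powers of the logarithms, and we do not remove them. The linear Keevash–Sudakov bound and a polynomial algorithm for median graphs are not proved here.

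**Method.** Given many edges of a Hamiltonian cycle, we find short windows around some of them whose union is an expander, and then rebuild the cycle inside these windows. Passing to a weak expander is an idea of Komlós and Szemerédi [9]. Our absorber is of the standard type used in [10, 12]; see [1] for related work on regular expanders. The network in Lemma 8 was suggested by the matching bases of [4].

## 2. Conventions

Logarithms have base 2. We write $N(X)$ for the set of vertices outside $X$ with a neighbour in $X$, and $\partial X$ for the set of edges leaving $X$.

In Sections 3–5, $\lambda$ is an integer exceeding a sufficiently large absolute constant, and all graphs have at most $2^\lambda$ vertices. A nonempty graph is

- an **expander** if $|N(X)|\ge\lambda^{-3}|X|$ whenever $X$ contains at most half its vertices;
- **thick** if $|N(Y)|\ge\lambda^{64}|Y|$ for every independent set $Y$.

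Adding edges preserves thickness.

We use two Chernoff bounds for random variables $X_i\in[0,b]$. If $\mathbb E[X_i\mid\text{past}]\le m_i$ for constants $m_i$, and $s\ge4\sum m_i$, then
$$\Pr\Big(\sum X_i\ge s\Big)\le e^{-s/(2b)}.\tag{1}$$
This follows from $e^x\le1+2x$ on $[0,1]$. If the $X_i$ are independent and their sum has mean $m$, then
$$\Pr\Big(\sum X_i\le m/2\Big)\le e^{-m/(8b)}.\tag{2}$$

We also use the following theorem of Olesker-Taylor and Zanetti [13].

**Mixing theorem.** Suppose that an $N$-vertex graph satisfies $|N(X)|\ge\Psi|X|$ whenever $|X|\le N/2$, where $\Psi>0$. Then there is a symmetric stochastic matrix $W$, supported on the edges and the diagonal, such that all entries of $W^t$ lie in $[\frac1{2N},\frac3{2N}]$ for $t\ge C\Psi^{-2}\log^2N$. Here $C$ is an absolute constant.

## 3. Linking in thick expanders

Fix a thick expander $K$ on $N$ vertices. Thickness gives $N\ge\lambda^{64}\alpha(K)$.

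**Lemma 5.** There is a symmetric stochastic matrix $D$, supported on the edges of $K$, with all entries at most $\lambda^{-63}$.

*Proof.* Put $k=\lambda^{63}$. It suffices to find a doubly stochastic matrix with this support and bound, and then symmetrize it. By max-flow min-cut, such a matrix exists if
$$e(X,Y)/k\ge|X|+|Y|-N$$
for all vertex sets $X,Y$, where $e(X,Y)$ counts ordered adjacent pairs.

Put $Q=X\cap Y$ and $S=V(K)\setminus(X\cup Y)$. The right side equals $|Q|-|S|$, and $e(X,Y)\ge\sum_{v\in Q}\deg_{K-S}(v)$.

Let $Q_0$ consist of the vertices of $Q$ with degree less than $k$ in $K-S$. It contains an independent set $J$ with $|J|\ge|Q_0|/k$. By thickness,
$$2k|J|\le|N(J)|\le|S|+k|J|.$$
Hence $|Q_0|\le|S|$, and $e(X,Y)/k\ge|Q|-|Q_0|\ge|Q|-|S|$. ∎

Fix $D$, take $W$ from the mixing theorem, and put $\ell=\lambda^9$. The mixing estimate holds for all $t\ge\ell$.

Call the rows of the matrices $DW^t$, $0\le t\le\ell$, the **test measures**. There are at most $2^{2\lambda}$ of them. Each is a probability measure giving every vertex mass at most $\lambda^{-63}$. A set $T$ is **$p$-sparse** if $\mu(T)\le p$ for every test measure $\mu$. Summing over the rows of $D$ shows that such a set has $|T|\le pN$.

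In the next two lemmas, $T$ is $p$-sparse and $\lambda^{-60}\le p\le\lambda^{-20}$.

**Lemma 6 (routing).** Consider any loopless multigraph on $T$ of maximum degree at most 8. Its edges can be realized by internally disjoint paths of $K$, with interiors outside $T$, so that $T$ together with these paths is $\lambda^{10}p$-sparse.

*Proof.* For a required pair $uv$, choose a walk $x_0,\dots,x_{2\ell}$ with probability proportional to
$$D(u,x_0)W(x_0,x_1)\cdots W(x_{2\ell-1},x_{2\ell})D(x_{2\ell},v).$$
For $t\le\ell$, the mixing estimate gives
$$\Pr(x_t=w)=\frac{(DW^t)(u,w)\,(W^{2\ell-t}D)(w,v)}{(DW^{2\ell}D)(u,v)}\le3(DW^t)(u,w).$$
By symmetry, the probability that the walk visits $w$ is at most
$$g_{uv}(w)=3\sum_{t=0}^{\ell}\big((DW^t)(u,w)+(DW^t)(v,w)\big).$$

Put $q=\lambda^{10}p$. Process the pairs in turn, letting $U$ consist of $T$ and all vertices used so far. Stop if $U$ ceases to be $q$-sparse.

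While $U$ is $q$-sparse, the next walk meets $U$ with probability at most $6(\ell+1)q\le1/2$. Sample it conditioned on avoiding $U$, and shorten $u,x_0,\dots,x_{2\ell},v$ to a path. Given the past, a vertex $w$ is added with probability at most $2g_{uv}(w)$.

Since $D$ is symmetric,
$$\sum_{u\in T}(DW^t)(u,w)=\sum_xD(x,T)W^t(x,w)\le p.$$
Therefore $\sum_{uv}2g_{uv}(w)\le48(\ell+1)p\le q/8$ for every $w$.

Apply (1) to the increments of $\mu(U)$ for a test measure $\mu$, with $b=(2\ell+1)\lambda^{-63}$ and $s=q/2$. The total increase reaches $q/2$ with probability at most $e^{-\lambda^4/12}$. With positive probability this happens for no test measure. In that case the process finishes with $U$ still $q$-sparse. ∎

**Lemma 7.** The graph $K-T$ contains at least $10pN$ disjoint odd cycles whose union with $T$ is $\lambda^{10}p$-sparse.

*Proof.* A graph with no odd cycle of length at most $2\lambda+1$ has an independent set containing a quarter of its vertices. To see this, grow a ball $B_r$ until $|B_{r+1}|\le2|B_r|$. Then $r\le\lambda$, so $B_r$ is bipartite. Keep its larger side, delete $B_{r+1}$, and repeat.

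A maximal family of disjoint odd cycles of length at most $2\lambda+1$ in $K-T$ therefore misses at most $4\alpha(K)$ vertices of $K-T$. So it contains at least $N/(3\lambda)$ cycles.

Keep each cycle independently with probability $\lambda^2p$. Since $pN\ge\lambda^4$, bound (2) shows that at least $10pN$ are kept with probability greater than $1/2$. Apply (1) with $s=\lambda^9p$ and $b=(2\lambda+1)\lambda^{-63}$. With probability greater than $1/2$, every test measure gives the kept cycles mass at most $\lambda^9p$. ∎

**Lemma 8.** Every $\lambda^{-60}$-sparse set $R$ lies in a set $Z$, with $|Z|\le\lambda^{-10}N$, that has the following property. For every matching $F$ of new edges on $R$, the multigraph $K[Z]+F$ has a Hamiltonian cycle containing $F$.

*Proof.* **A network.** Put $r=|R|+2$. Use Lemma 7 to choose distinct new vertices forming two singletons $s,t$ and pairs $U_0,\dots,U_r$. Enumerate $R\cup\{s,t\}$ as $p_1,\dots,p_r$. Let $\mathcal N$ be the abstract union of the complete graphs on $U_{i-1}\cup\{p_i\}\cup U_i$, for $1\le i\le r$. Its maximum degree is at most 7.

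For every matching $F$ on $R$, the graph $\mathcal N+F+st$ has a cycle containing $F+st$. To construct it, start with the edges of $F+st$ as disjoint paths and perform steps $i=1,\dots,r$. At step $i$, consider the path ends in $U_{i-1}\cup\{p_i\}$. If there are three, join two that belong to different paths. Extend the remaining ends, of which there are at most two, to distinct vertices of $U_i$. After step $r$ all ends lie in $U_r$. So there is exactly one path, and the edge inside $U_r$ closes it.

Use Lemma 6 to embed a subdivision of $\mathcal N$ in $K$. Let $S$ be its vertex set. It is $\lambda^{-40}$-sparse.

**Absorbers.** By Lemma 7, choose disjoint odd cycles outside $S$, one for each $v\in S$. By Lemma 6, join each $v$ to two distinct vertices of its cycle. Choosing the arc of the appropriate parity gives disjoint odd cycles
$$v,c_0,c_1,\dots,c_{2h-1},v,$$
each meeting $S$ only in $v$. The vertices $c_i$ and the number $h$ depend on $v$, and indices are taken modulo $2h$.

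Apply Lemma 6 once more to link $c_i$ to $c_{-i}$ for $1\le i<h$. Writing $\sim$ for these links, we obtain two paths:
$$c_0c_1\sim c_{-1}c_{-2}\sim c_2\cdots c_h,
\qquad
c_0\,v\,c_{-1}\sim c_1c_2\sim c_{-2}\cdots c_h.$$
They have the same ends, and their vertex sets differ only in $v$. In the same application of Lemma 6, connect all these gadgets in series from $s$ to $t$.

We now have a set $A$ disjoint from $S$ such that, for every $S'\subseteq S\setminus\{s,t\}$, some $s$–$t$ path has interior exactly $A\cup S'$. Put $Z=A\cup S$.

Given $F$, take a cycle through $F+st$ in the subdivided network. Replace $st$ by the path that absorbs exactly the unused vertices of $S$. This is the required cycle.

Lemmas 6 and 7 were applied five times in total, with $p=\lambda^{-60},\lambda^{-50},\dots,\lambda^{-20}$. Hence $Z$ is $\lambda^{-10}$-sparse. ∎

## 4. Rerouting a Hamiltonian cycle

In this section, $G_0$ is a graph and $H$ is a cycle on the same vertex set. The cycle need not be a subgraph of $G_0$. Fix $M\subseteq E(H)$ with
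$$|M|\ge\lambda^{68}\alpha(G_0).$$

The *$j$-window* of an edge $e\in E(H)$ consists of the $2j+2$ vertices within $H$-distance $j$ of its ends. For $I\subseteq M$, let $K_j(I)$ be the union of the $j$-windows of its edges. Define the *rim* $O_j(I)=K_{j+1}(I)\setminus K_j(I)$.

**Lemma 9.** There are a nonempty $I\subseteq M$ and $1\le j\le\lambda$ such that:

1. the $(j+1)$-windows of $I$ are disjoint;
2. $(G_0\cup H)[K_j(I)]$ is an expander;
3. $G_0[K_j(I)]$ and $G_0[O_j(I)]$ are thick.

*Proof.* For $0\le j\le\lambda$, put
$$\rho_j=\lambda^{66}\big(1-\tfrac1{2\lambda}\big)^{\lambda-j}\ge\lambda^{66}/2.$$
We decrease $j$ from $\lambda$, maintaining a nonempty set $I$ with disjoint $(j+1)$-windows and
$$\rho_j\,\alpha\big(G_0[K_{j+1}(I)]\big)\le|I|\le2^j.\tag{3}$$
For $j=\lambda$, take $\lfloor|M|/(2\lambda+4)\rfloor$ edges of $M$, spaced at least $2\lambda+4$ apart along $H$. Condition (3) is impossible for $j=0$. It therefore suffices to show that each stage either finishes the proof or leads to the next stage.

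Let $a=\alpha(G_0[K_{j+1}(I)])$. Start with $J=I$. While $|J|>|I|/2$, apply any available rule below.

- **(a)** If an independent set $Y$ violates thickness of $G_0[K_j(J)]$, discard from $J$ the edges whose $j$-windows meet $Y\cup N(Y)$.
- **(b)** If an independent set $Y$ violates thickness of $G_0[O_j(J)]$, discard the edges with a rim vertex in $Y\cup N(Y)$.
- **(c)** If $X$ violates expansion of $(G_0\cup H)[K_j(J)]$, let $J_0$ consist of the edges whose $j$-windows meet $N(X)$. Let $J_1$ consist of those whose $j$-windows lie in $X$. Remove both sets from $J$, discard $J_0$, and keep $J_1$ as a *piece*.

In each rule, neighbourhoods are taken in the graph named there. Each application shrinks $J$. If no rule applies while $|J|>|I|/2$, then $J$ satisfies the lemma. Otherwise, declare the final $J$ a piece too. Every piece has size at most $|I|/2$.

The union of the sets $Y$ used in (a) is independent, since each is removed together with its remaining neighbours. The same holds for (b). These two rules therefore discard at most
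$$2(\lambda^{64}+1)a\le5\lambda^{-2}|I|$$
edges in total.

Windows are connected, so in (c) every window meeting $X$ belongs to an edge of $J_0\cup J_1$. Thus
$$|J_0|\le\lambda^{-3}|X|\le3\lambda^{-2}(|J_0|+|J_1|).$$
Rule (c) consequently discards at most $3\lambda^{-2}|I|$ edges in total.

The pieces have total size at least $(1-\frac1{2\lambda})|I|\ge\rho_{j-1}a$. There are no edges between the sets $K_j(P)$ for different pieces $P$, so
$$\sum_P\alpha\big(G_0[K_j(P)]\big)\le a.$$
Some nonempty piece therefore satisfies (3) with $j-1$ in place of $j$. ∎

**Theorem 10 (rerouting).** There are a nonempty matching $I\subseteq M$ and a Hamiltonian cycle $H'$ of $G_0\cup H$ such that
$$E(H')\subseteq(E(H)\setminus I)\cup A\cup B,$$
where $A$ is a matching in $G_0[V(I)]$ and $|B|\le\lambda^{-8}|I|$. Moreover, $(G_0\cup H)-x$ is Hamiltonian for all but at most $\lambda^{-8}|I|$ vertices $x\in V(I)$.

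*Proof.* Take $I,j$ from Lemma 9, and write $K=K_j(I)$ and $O=O_j(I)$. Sparsity will refer to the thick expander $(G_0\cup H)[K]$.

Call the components of $H-K$ *segments*. Each is a path with two distinct ends in $O$. Every $o\in O$ has one $H$-neighbour $o^*$ in $K$, and these neighbours are distinct.

**Random choices.** Put $\theta=\lambda^{-61}$. Mark each segment independently with probability $\theta$. For each marked segment, choose a uniformly random end as its *socket*. Put
$$R_1=\{o^*:o\text{ is an end of a marked segment}\}.$$
Independently, choose $R_0\subseteq K$ by including each vertex with probability $\theta$. Put $R_2=R_0\setminus R_1$ and $R=R_1\cup R_2$. With positive probability, the following all hold.

- **(i)** $R$ is $\lambda^{-60}$-sparse.
- **(ii)** Every $G_0$-independent $Y\subseteq K$ has at least $2|Y|$ $G_0$-neighbours in $R_2$.
- **(iii)** Every $G_0$-independent $Y\subseteq O$ has at least $2|Y|$ $G_0$-neighbours that are sockets.

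To check this, group together the two vertices associated with each segment. Each quantity is then a sum of independent variables. For (i), each test measure of $R$ has mean at most $2\theta$, and (1) applies with $b=2\lambda^{-63}$ and $s=\lambda^{-60}$. The failure probability is at most $e^{-\lambda^3/4}$ per measure. For (ii) and (iii), thickness gives mean at least $\lambda^3|Y|/2$. By (2) with $b=2$, the failure probability is at most $e^{-\lambda^3|Y|/32}$. There are at most $2^{\lambda y}$ sets of size $y$, so a union bound suffices.

Fix such a choice, and take $Z\supseteq R$ from Lemma 8. Then
$$7|Z|\le7\lambda^{-10}(2\lambda+2)|I|\le\lambda^{-8}|I|.\tag{4}$$

**Building the cycle.** Delete from $H$ the edges of $I$, the vertices of $Z$, and all marked segments. What remains is a union $L$ of disjoint paths, with all ends in $K\cup O$.

As long as possible, add a $G_0$-edge joining ends of different paths. Call these the *greedy edges*.

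Each resulting path needs two attachments, one at each end; for a one-vertex path, both are at that vertex. Any $s$ required attachments involve at least $s/2$ paths. Choosing one of these attachments from each involved path gives a $G_0$-independent set of at least $s/2$ vertices.

By (ii), (iii) and Hall's theorem, we can therefore attach the ends in $K$ to distinct vertices of $R_2$, and the ends in $O$ to distinct sockets. Then attach every still unattached end $o$ of a marked segment to $o^*$.

A marked segment has only one socket, so its other end is attached to $R_1$. We thus obtain disjoint paths with both ends in $R$, whose interiors partition $V(H)\setminus Z$. Regard these paths as a matching on $R$. Lemma 8 closes them into a Hamiltonian cycle $H'$.

**Counting changes.** Let $B$ consist of:

- the at most $2|Z|$ edges of $H'$ incident with $Z$;
- the at most $|Z|$ attachments of path ends to sockets;
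- the at most $4|Z|$ greedy edges incident with an $H$-neighbour of $Z$.

By (4), $|B|\le\lambda^{-8}|I|$. A vertex of $L$ with no $H$-neighbour in $Z$ can have lost only an edge of $I$. So the other greedy edges form a matching $A$ on $V(I)$. All remaining edges of $H'$ belong to $E(H)\setminus I$.

Finally, let $x\in V(I)\setminus Z$. Delete $x$ from $L$ before adding the greedy edges. All ends still lie in $K\cup O$, so the same construction gives a cycle omitting exactly $x$. ∎

## 5. Proofs of Theorems 2 and 3

Take $\lambda$ to be the larger of $\lceil\log n\rceil$ and a sufficiently large constant. Write $\alpha=\alpha(G)$.

**Proof of Theorem 2.** For a Hamiltonian cycle $H$ and a node $X$, put $b_H(X)=|E(H)\cap\partial X|$. Choose $H$ to minimize $\sum_Xb_H(X)^2$. Let $X$ attain the maximum value $b$ of $b_H$, and suppose that $b\ge\lambda^{70}\alpha$.

Partition $V(G)$ into $X$, its sibling, and the siblings of its ancestors. There are at most $\lambda+1$ parts. Let $G_0$ consist of the edges of $G$ inside parts, so that $\alpha(G_0)\le(\lambda+1)\alpha$. Apply Theorem 10 with $M=E(H)\cap\partial X$.

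We claim that every node $Y$ satisfies
$$|A\cap\partial Y|\le|I\cap\partial Y|.$$
If $Y$ is a union of parts, the left side is zero. Otherwise $Y$ lies inside one part. Each edge of $A\cap\partial Y$ then has an end $u\in Y\cap V(I)$. The edge of $I$ at $u$ leaves that part, and hence leaves $Y$. Distinct edges of $A\cap\partial Y$ give distinct edges of $I$. This proves the claim.

Put $e(Y)=|B\cap\partial Y|$. Then $e(Y)\le b$ and $\sum_Ye(Y)\le2\lambda|B|$. We have
$$b_{H'}(Y)\le b_H(Y)+e(Y),
\qquad
b_{H'}(X)\le b-|I|+|B|\le b-|I|/2.$$
The sum of squares therefore changes by at most
$$-\tfrac12b|I|+3b\sum_Ye(Y)\le b|I|\big(-\tfrac12+6\lambda^{-7}\big)<0.$$
This contradicts the choice of $H$. ∎

**Proof of Theorem 3.** Call $v$ *bad* if $G-v$ is not Hamiltonian. Orient a Hamiltonian cycle $H$, and let $M$ consist of the edges from bad vertices to their successors.

If $|M|\ge\lambda^{68}\alpha$, apply Theorem 10 with $G_0=G$. The set $V(I)$ contains at least $|I|$ bad vertices, contradicting the last assertion of that theorem.

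For the consequence, apply the first assertion to the graph induced by a cycle of length $t$. If $t>C\alpha\log^{68}(2\alpha)$ and $C$ is large enough, then $t$ exceeds the bound $O(\alpha\log^{68}t)$ on the number of bad vertices. So there is a cycle of length $t-1$. Iterate from $t=n$. ∎

## 6. The kernel and the algorithm

Like [7], we decompose the graph into highly connected parts. The additional observation is that, once a part is made complete, a Hamiltonian cycle need leave it only $\alpha$ times. Polynomial connectivity is therefore enough.

**Lemma 11.** Given $G$ with at least three vertices and $k\ge1$, one can in polynomial time find either an independent set of size $k+1$ or a graph $G'$ with these properties:

1. $V(G')\subseteq V(G)$, $|V(G')|=O(k^4)$, and $G'\supseteq G[V(G')]$;
2. if $G$ is Hamiltonian, then so is $G'$;
3. from a Hamiltonian cycle of $G'$, one can find in polynomial time a Hamiltonian cycle of $G$ or an independent set of size $k+1$ in $G$.

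*Proof.* Whenever an independent set of size $k+1$ appears below, we return it and stop.

Put $c=2k^2+1$, and initialize $S$ with three vertices. While some component of $G-S$ can be disconnected by deleting fewer than $c$ vertices, add those vertices to $S$. Each step increases the number of components, and $k+1$ components give an independent set. We thus finish with $|S|=O(k^3)$ and at most $k$ components, each complete or $c$-connected.

Let $G^+$ be obtained by making each component complete. For each component $K$, find a maximum matching between $S\times\{1,2\}$ and $K$, where both copies of $s$ have the neighbours of $s$. Choose $K'\subseteq K$ of size $\min(|K|,2|S|)$ containing the matched vertices of $K$. Let $G'$ be the subgraph of $G^+$ induced by $S$ and all the sets $K'$. Property 1 holds.

**Property 2.** Take a Hamiltonian cycle of $G^+$, and treat the components with $K'\ne K$ in turn. The cycle meets $K$ in at most $|S|$ paths, so one of these has distinct ends. Associate the two cycle edges at each $s\in S$ with its two copies.

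By Kőnig's theorem, the auxiliary bipartite graph has a vertex cover consisting of one end of each matching edge. Let $P$ be its part among the copies and $Q$ its part in $K$. If a path end is attached through a copy in $P$, replace it by that copy's matching partner, which lies in $K'\setminus Q$. Otherwise the end lies in $Q\subseteq K'$, and we keep it.

Different paths receive disjoint sets of ends, and a path with distinct ends still has distinct ends. Join the new ends of each path inside the clique $K'$. Insert all remaining vertices of $K'$ into one path with distinct ends. After treating every component, we have a Hamiltonian cycle of $G'$.

**Property 3.** If $K'\ne K$, then $|K'|>|S|$, so the given cycle uses an edge inside $K'$. Inserting $K\setminus K'$ there for each such $K$ gives a Hamiltonian cycle $C$ of $G^+$.

We eliminate the added edges one component at a time. Let $G[K]$ be non-complete, and hence $c$-connected. Write $x^+$ for the successor of $x$ on the current cycle.

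Suppose that more than $k$ vertices $x\in K$ have $x^+\notin K$. Either their successors give an independent set, or two of them, $x^+$ and $y^+$, are adjacent in $G$. In the latter case replace $xx^+,yy^+$ by $xy,x^+y^+$. Repeat until $C$ leaves $K$ at most $k$ times.

Now delete all edges of $C$ inside $K$, and discard isolated vertices. At least one edge is deleted, since $|K|>k$. We obtain at most $k$ paths with ends in $K$. They cover $V(G)\setminus K$ and use at most $2k$ vertices of $K$.

Join these paths cyclically by successive shortest paths in $G[K]$, with interiors avoiding all vertices already used. Each joining path is induced, so it has at most $2k$ vertices or yields an independent set of size $k+1$. At most $2k+k(2k-2)<c$ vertices of $K$ are used, so all the joining paths exist. Call the resulting cycle $C$ again. It has an edge inside $K$.

Extend $C$ by the Chvátal–Erdős argument [3]. Let $U$ be a component of $G[K]-V(C)$, and let $T$ be its neighbourhood in $G[K]$. If two vertices of $T$ are consecutive on $C$, insert a path through $U$ between them.

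Otherwise some vertex of $K\cap V(C)$ is outside $T$. So $T$ separates $G[K]$, and $|T|\ge c\ge2k+1$. At least $k+1$ vertices of $T$ have their successors in $K$. Either these successors are independent, or two of them, $x^+$ and $y^+$, are adjacent. In the latter case replace $xx^+,yy^+$ by $x^+y^+$ and an $x$–$y$ path through $U$.

Each extension enlarges $C$, changes only edges inside $K$, and leaves an edge inside $K$. Eventually $C$ is spanning and uses no added edge inside $K$. Treating $K$ introduces no added edge in another component, so we can treat all components in turn. ∎

**Proof of Theorem 1.** Lemma 11 gives the kernel. In time $2^{O(k\log(2k))}$, search $G'$ for an independent set of size $k+1$. Such a set is also independent in $G$. We may therefore assume $\alpha(G')\le k$.

Fix a hierarchy on $V(G')$. By Theorem 2, it suffices to look for a Hamiltonian cycle with at most $w=O(k\log^{70}(2k))$ edges leaving each node.

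We use dynamic programming. A state at a non-root node $X$ is a set of at most $w$ edges of $\partial X$, partitioned into pairs. It is feasible if $G'[X]$ can be partitioned into paths, one for each pair, whose two ends are incident with the two edges of that pair. There are $|V(G')|^{O(w)}$ states.

Feasibility at leaves is immediate. At an internal node, try all pairs of feasible states of its children that agree on the edges between them. Joining their pairings determines the resulting paths and cycles. Reject a combination containing a cycle, except at the root, where we require exactly one cycle. The total time is $2^{O(k\log^{71}(2k))}$. Properties 2 and 3 of Lemma 11 complete the algorithm.

Finally, a graph with at least three vertices has a cover by at most $p$ disjoint paths exactly when adding $p$ universal vertices makes it Hamiltonian. This creates no new independent set of size at least two. Trying all $p$ gives a minimum path cover. ∎

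## 7. Fibonacci dimension

Let $G$ be a median graph with at least one edge, embedded isometrically in a hypercube of least dimension $\operatorname{idim}(G)$. Such an embedding can be computed in polynomial time; see [2]. Each coordinate partitions $V(G)$ into two *semicubes* $S$ and $\bar S$.

Two coordinates *cross* if all four intersections of their semicubes are nonempty. We use two standard properties of median graphs: at most $d$ coordinates cross pairwise, and pairwise intersecting semicubes have a common vertex.

For a set $\Pi$ of coordinates and $p\ge1$, a **$p$-necklace** is a cyclic sequence consisting of one semicube from each coordinate of $\Pi$ and $p$ copies of $\varnothing$, in which consecutive terms are disjoint. The main characterization in [2] says that
$$\operatorname{fdim}(G)=\operatorname{idim}(G)+p-1,\tag{5}$$
where $p$ is least such that the set of all coordinates has a $p$-necklace.

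Chains of nested semicubes give large independent sets in the disjointness graph. The next lemma shortens such chains. Its proof repeatedly uses the fact that replacing a term by a subset preserves disjointness from its neighbours.

**Lemma 12.** Put $m=8d+11$. Suppose that $c_1\subsetneq\dots\subsetneq c_{2m}$ are semicubes of coordinates in $\Pi$. Let $\Pi'$ be obtained by deleting the coordinates of $c_m$ and $c_{m+1}$. Then $\Pi$ has a $p$-necklace if and only if $\Pi'$ does.

*Proof.* A *partial necklace* is a $p$-necklace for a set obtained from $\Pi$ by omitting an even number of chain coordinates. Call terms $c_i$ *low* and terms $\bar c_i$ *high*. Let $a$ and $b$ be their respective numbers.

**Claim.** If $a\ge m-1$, there is a partial necklace with smaller $a$ and no larger $b$ that retains any one prescribed low term.

Consider the other low terms $x$ and their successors $T$, and call each pair $(x,T)$ a *link*. Every such $T$ is disjoint from $c_1$. In particular it is not low, so the links occupy disjoint positions.

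Order the nonempty successors by inclusion, and declare the copies of $\varnothing$ incomparable with everything. There are more than $4(2d+2)$ links. Their successors therefore contain an antichain of size $2d+3$ or a chain of size five.

Two links pointing in the same direction can be *switched* by reversing an arc:
$$x,T,\dots,x',T'\quad\longmapsto\quad x,x',\dots,T,T'.$$

*Antichain case.* Any $d+1$ members of the antichain include two disjoint members. This is clear if one is empty. Otherwise two do not cross; they are incomparable and both avoid $c_1$, so they are disjoint.

Switch two links with disjoint successors. Of the other $2d+1$ links of the antichain, $d+1$ now point in the same direction, so we can make a second such switch. The only invalid adjacencies are two pairs of low terms. Replace each pair by its smaller member. This decreases $a$ by two.

*Chain case.* Let $T^*$ be the largest of the five successors. List the other four links in cyclic order. Switch the first two, and then the last two. The invalid adjacencies form four disjoint pairs of nested terms. Replace each pair by its smaller member.

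This removes two low terms and two successors $h,h'\subset T^*$. Restore those successors by replacing $T^*$ with the sequence $h,\overline{T^*},h'$. If $T^*$ was high, both $a$ and $b$ decrease by one. Otherwise $a$ decreases by two and $b$ is unchanged.

In both cases exactly two more chain coordinates are omitted. This proves the claim.

Now start with a necklace for either $\Pi$ or $\Pi'$. Reversing and complementing the chain preserves $\Pi'$, so we may assume $a\ge b$. Then $a\ge m-1$ and $b\le m$, and some low term $c_j$ has $j\ge m-1$. Apply the claim, retaining $c_j$, until $a\le m-2$.

Replace the low terms, in increasing order, by $c_1,\dots,c_a$. Similarly replace the high terms by $\bar c_{2m},\dots,\bar c_{2m-b+1}$. Each term is replaced by a subset. Let $S$ be the term now in the position of $c_j$, and let $Q$ be its successor. Then $Q\cap c_j=\varnothing$.

Take as target either $\Pi$ or, if $b\le m-1$, the set $\Pi'$. The missing target coordinates correspond to an even chain $h_1\subsetneq\dots\subsetneq h_{2s}$, with
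$$S\subset h_1=c_{a+1}\subseteq c_j.$$
Between $S$ and $Q$, insert
$$\bar h_{2s},\,h_s,\,\bar h_{2s-1},\,h_{s-1},\,\dots,\,\bar h_{s+1},\,h_1.$$
This gives a necklace for the target.

It remains to obtain $\Pi'$ when $b=m$. In that case $s\ge1$, so the construction for $\Pi$ gives fewer than $m$ low terms. Exchange the roles of low and high, and repeat the argument. ∎

**Proof of Theorem 4.** Apply Lemma 12 until no chain of $2m$ semicubes remains. This takes polynomial time and preserves the least $p$ in (5). Let $\Pi$ be the remaining set of coordinates.

For $v\in V(G)$, let $X_v$ be the graph whose vertices are the semicubes of $\Pi$ avoiding $v$, with disjoint semicubes adjacent. We claim that the least $p$ equals the minimum, over $v$, of the path cover number of $X_v$.

A cover of $X_v$ by $p$ paths clearly gives a $p$-necklace. Conversely, choose a $p$-necklace minimizing the sum of the sizes of its terms. If two terms satisfy $S\cup T=V(G)$, replace $S$ by $\bar T$ and $T$ by $\bar S$. Both strictly shrink, a contradiction. So the complements of the terms intersect pairwise and have a common vertex $v$. Deleting the empty terms gives a cover of $X_v$ by at most $p$ paths.

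In an independent set of $X_v$, incomparable semicubes cross, since they intersect and both avoid $v$. Its antichains therefore have size at most $d$, and its chains have size less than $2m$. Hence $\alpha(X_v)\le2md=O(d^2)$. Applying Theorem 1 to each $X_v$ proves the first assertion.

Now let $G$ be the simplex graph of a graph $F$. By [2, Section 4], the complement $\bar F$ can be recovered in polynomial time, and the least $p$ is its path cover number. Since $\alpha(\bar F)=d$, Theorem 1 proves the second assertion. ∎

## References

1. D. Bradač, O. Janzer, *Hamiltonicity of regular sublinear expanders*, arXiv:2605.15043.
2. S. Cabello, D. Eppstein, S. Klavžar, *The Fibonacci dimension of a graph*, Electron. J. Combin. 18(1) (2011), P55; arXiv:0903.2507.
3. V. Chvátal, P. Erdős, *A note on Hamiltonian circuits*, Discrete Math. 2 (1972), 111–113.
4. M. Cygan, S. Kratsch, J. Nederlof, *Fast Hamiltonicity checking via bases of perfect matchings*, J. ACM 65 (2018).
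5. A. Dankovics, *Low independence number and Hamiltonicity implies pancyclicity*, arXiv:1809.07736.
6. N. Draganić, D. Munhá Correia, B. Sudakov, *Pancyclicity of Hamiltonian graphs*, arXiv:2209.03325.
7. F. V. Fomin, P. A. Golovach, N. Jedličková, J. Kratochvíl, D. Sagunov, K. Simonov, *Path cover, Hamiltonicity, and independence number: an FPT perspective*, STOC 2026; arXiv:2403.05943.
8. P. Keevash, B. Sudakov, *Pancyclicity of Hamiltonian and highly connected graphs*, J. Combin. Theory Ser. B 100 (2010); arXiv:0903.4567.
9. J. Komlós, E. Szemerédi, *Topological cliques in graphs II*, Combin. Probab. Comput. 5 (1996).
10. D. Kühn, D. Osthus, *On Pósa's conjecture for random graphs*, SIAM J. Discrete Math. 26 (2012).
11. C. Lee, B. Sudakov, *Hamiltonicity, independence number, and pancyclicity*, arXiv:1104.3334.
12. R. Montgomery, *Spanning trees in random graphs*, Adv. Math. 356 (2019).
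13. S. Olesker-Taylor, L. Zanetti, *Geometric bounds on the fastest mixing Markov chain*, Probab. Theory Related Fields 188 (2024); arXiv:2111.05816.
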